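# Torsion and universality in configuration spaces of graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture that ordered configuration spaces of graphs have torsion-free homology. In fact, every finite complex is, after suspension, a stable retract of both the ordered and the unordered configuration spaces of some planar graph. The same holds for every simple graph of sufficiently large minimum degree. We also disprove the conjecture that matching complexes of planar graphs are contractible or wedges of spheres.

## 1. Introduction

All graphs are finite, and homology is integral. For a graph $\Gamma$, let
$$F_n(\Gamma)=\{x\in\Gamma^n: x_i\ne x_j\text{ for }i\neq j\},\qquad U_n(\Gamma)=F_n(\Gamma)/S_n .$$
The components of these spaces are classifying spaces for the pure and the full graph braid groups.

### Previous results

Farber and Hanbury [FH, §8] conjectured that $H_1(F_2(\Gamma))$ is always torsion-free, and Ko and Park [KP] proved this. The general form of the problem was stated by Chettih and Lütgehetmann [CL], and appears as a folklore conjecture in [HKW, Conjecture 1.7].

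**Torsion-freeness conjecture.** *The homology of $F_n(\Gamma)$ is torsion-free for every graph $\Gamma$ and every $n$.*

Chettih and Lütgehetmann proved it for trees with loops. Hainaut, Knudsen and Wawrykow [HKW] proved an asymptotic version: the leading growth of the Betti numbers is independent of the coefficient field.

For unordered configurations, Ko and Park showed that, for $n\geq 2$, the group $H_1(U_n(\Gamma))$ has torsion exactly when $\Gamma$ is nonplanar. Recently An [An] found torsion of every finite order in the homology of $U_n(\Gamma)$ for nonplanar complete bipartite graphs. He notes that no torsion is known in the ordered case. He also notes that the conjecture would force $p\le n$ whenever $H_*(U_n(\Gamma))$ has $p$-torsion, a bound that his examples satisfy. To our knowledge, no torsion was known for any planar graph, in either setting.

### New results

**Theorem A.** *The group $H_3(F_5(K_{5,10}))$ has a direct summand $\mathbb Z/3$. Hence the torsion-freeness conjecture is false.*

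The failure is far more general. Write $\Sigma$ for unreduced suspension, based at a pole. A based space $Z$ is a *stable retract* of $X$ if $\Sigma^\infty Z$ is a retract of $\Sigma^\infty X_+$ in the stable homotopy category. If $\Sigma^rK$ is a stable retract of $X$, then $\widetilde H_i(K)$ is a direct summand of $H_{i+r}(X)$ for every $i$. The same is true in every generalized homology theory.

From now on, $K$ is a nonempty finite simplicial complex with $s$ nonempty faces. All implied constants are absolute.

**Theorem B (planar universality).** *There are a connected simple bipartite planar graph $\Gamma_K$ with $O(s^4)$ edges, and positive integers $r,n_0=O(s^4)$, with the following property. For every graph $\Gamma$ containing $\Gamma_K$ as a subgraph and every $n\ge n_0$, the space $\Sigma^rK$ is a stable retract of both $F_n(\Gamma)$ and $U_n(\Gamma)$.*

**Corollary.** *Every finitely generated abelian group is a direct summand of both $H_i(F_n(\Gamma))$ and $H_i(U_n(\Gamma))$ for some planar graph $\Gamma$ and some $i,n$. For $\mathbb Z/q$ with $q\geq 2$, one can take $n=O((\log q)^4)$. In particular, the predicted bound $p\le n$ fails.*

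Nor is the phenomenon confined to specially constructed graphs.

**Theorem C.** *For every $K$ there is an integer $d$ with the following property. If $\Gamma$ is any simple graph of minimum degree at least $d$, then for some $r$ and all sufficiently large $n$, the space $\Sigma^rK$ is a stable retract of both $F_n(\Gamma)$ and $U_n(\Gamma)$.*

The proofs use the *matching complex* $M(G)$, whose faces are the sets of pairwise disjoint edges of $G$. Write $\operatorname{sd}G$ for the graph obtained by subdividing every edge of $G$ once.

**Theorem D.** *There are a simple bipartite planar graph $G$ with $O(s^4)$ edges and an integer $r=O(s^4)$ such that $\Sigma^rK$ is a homotopy retract of $M(\operatorname{sd}G)$.*

Bayer, Jelić Milutinović and Vega [BJV] proved that the matching complex of an outerplanar graph is contractible or homotopy equivalent to a wedge of spheres. They conjectured the same for all planar graphs. Theorem D with $K=\mathbb{RP}^2$ disproves this.

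Section 2 splits matching complexes off configuration spaces and proves Theorem A. Section 3 proves Theorem D. Its main ingredient is an eleven-vertex planar graph that behaves like an edge with three ends. Sections 4 and 5 prove Theorems B and C.

## 2. Splitting off matching complexes

### 2.1 A cube complex

Let $B$ be a simple bipartite graph with parts $[m]=\{1,\dots,m\}$ and $C$, having at least one edge. We call the elements of $[m]$ *particles*.

For $k\in[m]$, let $\Theta_k(B)$ be the graph with two vertices $-$ and $+$, joined by one edge for each edge $kc$ of $B$. We also call this edge $kc$, and give it a coordinate in $[-1,1]$ running from $-$ to $+$. Let
$$Y(B)\subset\Theta_1(B)\times\dots\times\Theta_m(B)$$
be the subcomplex formed by the cells whose edge factors are a matching of $B$. Thus each $c\in C$ is used by at most one particle at a time. This is a variant of the configuration spaces with sinks of [CL].

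Put $Y^k(B)=\{y\in Y(B):y_k=-\}$, and consider the quotient map
$$\kappa:Y(B)_+\longrightarrow Z(B)=Y(B)\Big/\bigcup_kY^k(B).$$

**Lemma 1.** *There is a homeomorphism $Z(B)\cong\Sigma M(B)$, natural with respect to adding edges to $B$. The map $\kappa$ has a stable section.*

*Proof.* The set of $u\in[0,1]^{E(B)}$ whose support is a matching is a cone with base $\{\max_e u_e=1\}\cong M(B)$. Map this cone to $Y(B)$ as follows. If $u_{kc}>0$, put $y_k$ at coordinate $1-2u_{kc}$ on the edge $kc$. If there is no such $c$, put $y_k=+$.

The base maps into $\bigcup_k Y^k$, and its complement maps bijectively onto the complement of $\bigcup_k Y^k$. This gives the homeomorphism.

For the second assertion we use the usual argument for splitting a suspended product. Put $Z_0=Y(B)_+$ and $Z_k=Y(B)/(Y^1\cup\dots\cup Y^k)$. Setting $y_k=-$ retracts $Y(B)$ onto $Y^k$ and preserves every $Y^j$. It therefore retracts $Z_{k-1}$ onto the subcomplex that is collapsed to form $Z_k$. So $Z_{k-1}\to Z_k$ has a stable section. Compose these sections. ∎

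### 2.2 Realizations in a graph

Let $B\subset B'$ be bipartite graphs as above with the same parts $[m]$ and $C$, where $C$ is now a set of vertices of a graph $\Gamma$. A *realization of $(B,B')$ in $\Gamma$* consists of subsets $T_k\subset\Gamma$ and continuous maps $f_k:\Theta_k(B)\to\Gamma$, for $k\in[m]$, satisfying four conditions.

- **(R1)** Every point of the topological boundary of $T_k$ is a vertex $c\in C$ with $kc\in E(B')$.
- **(R2)** We have $f_k(+)\in T_k$ and $f_k(-)\notin T_k$, and neither point lies in $C$. The image of the edge $kc$ contains no point of $C$ other than $c$.
- **(R3)** If $k\ne l$ and $f_k(y)=f_l(y')$, then $y$ and $y'$ are interior points of edges $kc$ and $lc$, for the same $c$.
- **(R4)** If $k\ne l$, the image of $f_l$ misses $T_k$.

A *spare edge* is an open edge of $\Gamma$ that misses all the sets $T_k$ and the images of all the maps $f_k$.

The maps $f_k$ produce configurations, and the sets $T_k$ detect them. The conditions place no restriction on the rest of $\Gamma$.

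**Proposition 2.** *Suppose that $(B,B')$ has a realization in $\Gamma$. Suppose also that $n=m$, or that $n>m$ and there is a spare edge. Then the inclusion $\Sigma M(B)\to\Sigma M(B')$ factors stably through $F_n(\Gamma)_+$, and also through $U_n(\Gamma)_+$.*

*In particular, if $M(B)\to M(B')$ has a left homotopy inverse, then $\Sigma M(B)$ is a stable retract of both $F_n(\Gamma)$ and $U_n(\Gamma)$.*

*Proof.* By (R3), the maps $f_k$ define a map $f:Y(B)\to F_m(\Gamma)$.

**Step 1: a map $R:F_m(\Gamma)\to Y(B')$.** Fix a metric on $\Gamma$. By (R2) and compactness, we can choose $\varepsilon_0>0$ such that:

- the $\varepsilon_0$-balls about the points of $C$ are disjoint and contain no point $f_k(\pm)$;
- the ball about $c$ misses the image of every edge $kc'$ with $c'\ne c$.

For $x\in F_m(\Gamma)$, let $\varepsilon(x)$ be the minimum of $\varepsilon_0$ and the numbers $\frac12\operatorname{dist}(x_i,x_j)$ for $i\ne j$. This is a positive continuous function.

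Let $\eta_k(x)$ be $+$ if $x_k\in T_k$, and $-$ otherwise. If $\operatorname{dist}(x_k,c)<\varepsilon(x)$ for some $c$ with $kc\in E(B')$, let $R_k(x)$ be the point of the edge $kc$ of $\Theta_k(B')$ with coordinate
$$\eta_k(x)\,\operatorname{dist}(x_k,c)/\varepsilon(x).$$
Otherwise let $R_k(x)$ be the vertex $\eta_k(x)$.

By (R1), the sign $\eta_k$ is locally constant except possibly where this coordinate is zero. Hence $R_k$ is continuous. At most one particle has distance less than $\varepsilon(x)$ from a given $c$, so $R=(R_1,\dots,R_m)$ takes values in $Y(B')$.

By (R2) and the choice of $\varepsilon_0$, if $y_k$ is a vertex then $R_k(f(y))$ is the same vertex. If $y_k$ lies on the edge $kc$, then $R_k(f(y))$ lies on the same closed edge. Thus $Rf$ carries each closed cube into itself. Linear interpolation in the cubes shows that
$$Rf\ \text{ is homotopic to the inclusion }\ Y(B)\subset Y(B').\tag{1}$$

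**Step 2: ordered configurations.** Extend $f$ to $\hat f:Y(B)\to F_n(\Gamma)$ by placing the last $n-m$ particles at fixed distinct points of the spare edge. Forgetting these particles recovers $f$. Hence $\kappa'Rf$ factors through $F_n(\Gamma)_+$, where $\kappa'$ is the quotient map for $B'$.

By (1), $\kappa'Rf$ is homotopic to $\kappa$ followed by the inclusion $Z(B)\to Z(B')$. Precomposing with the stable section of Lemma 1 gives the required factorization.

**Step 3: unordered configurations.** Let $\bar f:Y(B)\to U_n(\Gamma)$ be induced by $\hat f$. Consider the finite covering
$$E=F_n(\Gamma)/S_{n-m}\longrightarrow U_n(\Gamma),$$
where $S_{n-m}$ permutes the last $n-m$ particles. Let $p:E\to F_m(\Gamma)$ forget those particles.

This covering has a stable transfer $\operatorname{tr}:U_n(\Gamma)_+\to E_+$. Transfer is natural under pullback, and for a trivial covering it is the sum of the inclusions of the sheets [Ad, Chapter 4].

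The pullback of our covering along $\bar f$ is trivial, with sheets indexed by the injections $\pi:[m]\to[n]$. Therefore, stably,
$$\kappa'\circ R\circ p\circ\operatorname{tr}\circ\bar f=\sum_\pi\kappa'Rf_\pi,\qquad f_\pi=(\hat f_{\pi(1)},\dots,\hat f_{\pi(m)}).$$

Suppose that $\pi(k)\ne k$ for some $k$. By (R4) or the definition of a spare edge, the $k$th coordinate of $f_\pi$ never lies in $T_k$. So $R_kf_\pi$ takes values in the part of $\Theta_k(B')$ with coordinate at most $0$. Slide this coordinate along its edge to the vertex $-$. This is a homotopy in $Y(B')$ from $Rf_\pi$ to a map into $Y^k(B')$. Hence $\kappa'Rf_\pi$ is null.

The sum thus reduces to $\kappa'Rf$, which therefore factors stably through $U_n(\Gamma)_+$. We conclude as in Step 2. ∎

### 2.3 Proof of Theorem A

Let the parts of $K_{5,10}$ be $C$, with $|C|=5$, and $\{s_1,\dots,s_5,t_1,\dots,t_5\}$. Take $B=B'=K_{5,5}$. Let $T_k$ be the open star of $t_k$, and let $f_k$ map the edge $kc$ homeomorphically onto the path $s_k,c,t_k$.

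Conditions (R1)–(R4) hold, so $\Sigma M(K_{5,5})$ is a stable retract of $F_5(K_{5,10})$. The complex $M(K_{5,5})$ is the $5\times5$ chessboard complex, and $H_2(M(K_{5,5}))\cong\mathbb Z/3$; see [SW]. ∎

## 3. Matching complexes of planar graphs

### 3.1 Replacing an edge of a hypergraph

A *hypergraph* $H$ is a finite vertex set together with a finite family of subsets, called edges. Repeated edges are allowed. Its matching complex $M(H)$ is defined as for graphs. We call $H$ *planar* if its vertex–edge incidence graph is planar.

Let $Q$ be a hypergraph with a nonempty set of distinguished vertices, called *terminals*. Define subcomplexes $M^0\subset M^1\subset M(Q)$ as follows:

- $M^0$ consists of the matchings that cover no terminal;
- $M^1$ consists of the matchings that leave at least one terminal uncovered.

We call $Q$ a *$d$-gadget* if there are maps $\alpha:S^d\to M^0$ and $\beta:M^1\to S^d$ such that $\beta\alpha\simeq\mathrm{id}$ and $\alpha$ is null-homotopic in $M(Q)$.

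**Lemma 3.** *Let $H'$ be obtained from $H$ by deleting an edge $e$ and attaching a $d$-gadget $Q$, with its terminals identified bijectively with the vertices of $e$. Then $\Sigma^{d+1}M(H)$ is a homotopy retract of $M(H')$.*

*Proof.* Let $A=M(H-e)$, and let $L\subset A$ consist of the matchings that cover no vertex of $e$. Then $M(H)=A\cup(L*\{e\})$, so
$$\Sigma^{d+1}M(H)=M(H)*S^d=(A*S^d)\cup(L*D^{d+1}).$$
Inside $A*M(Q)$ we have
$$(A*M^0)\cup(L*M(Q))\ \subset\ M(H')\ \subset\ (A*M^1)\cup(L*M(Q)).$$
Since $\alpha$ is null-homotopic in $M(Q)$ and the disc is contractible, $\alpha$ and $\beta$ extend to maps of pairs
$$\alpha:(D^{d+1},S^d)\to(M(Q),M^0),\qquad\beta:(M(Q),M^1)\to(D^{d+1},S^d).$$
Their composite is homotopic to the identity as a map of pairs. Hence $\mathrm{id}*\alpha$ and $\mathrm{id}*\beta$ restrict to maps
$$\Sigma^{d+1}M(H)\to M(H')\to\Sigma^{d+1}M(H)$$
whose composite is homotopic to the identity. ∎

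**Lemma 4.** *Let $P_1,P_2$ be disjoint nonempty sets of terminals, and let $a,b,c$ be three further vertices. The hypergraph with edges*
$$e_1=P_1\cup\{a\},\quad e_2=\{a,b\},\quad e_3=\{b,c\},\quad e_4=\{c\}\cup P_2$$
*is a $0$-gadget.*

*Proof.* Its matching complex is the path $e_3,e_1,e_4,e_2$. The subcomplex $M^0$ consists of the two endpoints, and $M^1$ is the complement of the open middle edge. ∎

The next lemma is the key step.

**Lemma 5.** *Let $Q$ be the graph with terminals $x,y,z$, further vertices $1,\dots,8$, and the fourteen edges*
$$12,\ 23,\ 34,\ 45,\ 15,\qquad46,\ 56,\ 67,\ 78,\qquad x1,\ x2,\ x8,\ y3,\ z7 .$$
*Then $Q$ is a $2$-gadget. It embeds in a disc with its terminals on the boundary.*

*Proof.* **The embedding.** Draw the cycle $x,2,3,4,6,7,8$. Inside it, draw the path $x,1,5,6$ and then the edges $12$ and $45$. Draw the pendant edges $y3$ and $z7$ outside the cycle. All three terminals lie on the outer face.

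**The map $\alpha$.** Consider the subgraph formed by the pentagon $1,2,3,4,5$ and the disjoint path $6,7,8$. The matching complex of the pentagon is the $5$-cycle with consecutive vertices $12,34,15,23,45$. That of the path consists of the two points $67$ and $78$. Their join is a $2$-sphere $S\subset M^0$. Let $\alpha$ be its inclusion.

**The null-homotopy.** Let $A_1\subset M(Q)$ consist of the matchings that contain neither $23$ nor $34$. Let $A_2$ consist of those that contain neither $67$ nor $78$. Then $A_1$ and $A_1\cap A_2$ are cones with apex $y3$, and $A_2$ is a cone with apex $z7$. So $A=A_1\cup A_2$ is contractible, and $M(Q)\to M(Q)/A$ is a homotopy equivalence.

Every face outside $A$ contains exactly one of the four $1$-simplices $\Delta=\{e,f\}$ with $e\in\{23,34\}$ and $f\in\{67,78\}$. Writing $L_\Delta$ for the link of $\Delta$ in $M(Q)$, we obtain
$$M(Q)/A=\bigvee_\Delta(\Delta*L_\Delta)/(\partial\Delta*L_\Delta).$$
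The link of $\Delta$ in $S$ consists of two points. In each case they are joined by a path $P_\Delta\subset L_\Delta$:

| $\Delta$ | link in $S$ | consecutive vertices of $P_\Delta$ |
|---|---|---|
| $\{23,67\}$ | $15,\ 45$ | $15,\ x8,\ 45$ |
| $\{34,67\}$ | $15,\ 12$ | $15,\ x8,\ 12$ |
| $\{23,78\}$ | $15,\ 45$ | $15,\ 46,\ x1,\ 45$ |
| $\{34,78\}$ | $15,\ 12$ | $15,\ x2,\ 56,\ 12$ |

So the image of $S$ in $M(Q)/A$ lies in the contractible subspace
$$\bigvee_\Delta(\Delta*P_\Delta)/(\partial\Delta*P_\Delta).$$
Hence $\alpha$ is null-homotopic in $M(Q)$.

**The map $\beta$.** The next table lists four matchings, together with all edges of $Q$ disjoint from each.

| matching | edges disjoint from it |
|---|---|
| $\sigma_1=\{23,45,78\}$ | $x1$ |
| $\sigma_2=\{x1,23,67\}$ | $45$ |
| $\sigma_3=\{x1,45,z7\}$ | $23,\ y3$ |
| $\sigma_4=\{x1,23,45\}$ | $67,\ 78,\ z7$ |

In each row the listed edges pairwise meet. So the only faces properly containing some $\sigma_i$ are
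$$\tau_1=\sigma_1\cup\sigma_4,\qquad\tau_2=\sigma_2\cup\sigma_4,\qquad\tau_3=\sigma_3\cup\sigma_4,\qquad\sigma_3\cup\{y3\}.$$
The first three belong to $M^1$. The last covers all three terminals, so it does not.

In $M^1$ we can therefore perform the elementary collapses $(\sigma_2,\tau_2)$, $(\sigma_3,\tau_3)$ and $(\sigma_4,\tau_1)$, in this order. Every removed face contains $x1$, so the resulting complex $M'$ still contains $S$. The triangle $\sigma_1$ belongs to $S$ and is a maximal face of $M'$.

Let $\beta$ be the retraction $M^1\to M'$, followed by the map $M'\to\sigma_1/\partial\sigma_1\cong S^2$ that collapses everything outside the interior of $\sigma_1$. With a suitable choice of orientation, $\beta\alpha$ has degree one. ∎

### 3.2 Removing crossings

The *independence complex* $\operatorname{Ind}(G)$ of a simple graph $G$ has the independent vertex sets as its faces. Apart from the size bound, the next lemma is due to Skwarski [Sk]. We give a complete proof, using Csorba's subdivision move [Cs] and a special case of Barmak's star cluster argument [Ba].

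**Lemma 6.** *There is a simple planar graph $G_1$ with $O(s^4)$ vertices and edges such that $\operatorname{Ind}(G_1)\simeq\Sigma^rK$ for some $r=O(s^4)$.*

*Proof.* We begin with an observation. Suppose that $G'$ consists of an induced subgraph $G_0$ together with new vertices that induce a complete bipartite graph with parts $V_1,V_2$, where $1\le|V_i|\le2$. Let $L_i$ consist of the faces $\sigma$ of $\operatorname{Ind}(G_0)$ such that some vertex of $V_i$ has no neighbour in $\sigma$. Then
$$L_1\cup L_2=\operatorname{Ind}(G_0)\quad\Longrightarrow\quad\operatorname{Ind}(G')\simeq\Sigma(L_1\cap L_2).\tag{2}$$
Indeed, let $X_i$ be the union of the closed stars in $\operatorname{Ind}(G')$ of the vertices of $V_i$. It is either a cone or a union of two cones meeting in a cone, so it is contractible. The hypothesis gives $X_1\cup X_2=\operatorname{Ind}(G')$, and we have $X_1\cap X_2=L_1\cap L_2$. This proves (2).

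We use three moves on a simple graph $G$.

**(a)** Replace an edge $uv$ by a path $u,a,b,c,v$. This suspends the independence complex up to homotopy. To see this, apply (2) with $V_1=\{a,c\}$ and $V_2=\{b\}$, so that $L_1=\operatorname{Ind}(G)$ and $L_2=\operatorname{Ind}(G-uv)$.

**(b)** Suppose that $uu'$ and $vv'$ are disjoint edges, and that a third edge, called a *witness*, joins $\{u,u'\}$ to $\{v,v'\}$. Delete $uu'$ and $vv'$. Add a new $4$-cycle $a,b,a',b'$ and the edges $au,a'u',bv,b'v'$.

This also suspends the independence complex up to homotopy. Take $V_1=\{a,a'\}$ and $V_2=\{b,b'\}$ in (2). Then $L_1\cap L_2=\operatorname{Ind}(G)$. The hypothesis of (2) holds because the witness prevents an independent set from containing all of $u,u',v,v'$.

If the two edges cross once in a drawing and have no other crossings, we draw the $4$-cycle around the crossing. The move then removes that crossing.

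**(c)** Suppose that $u,v$ are distinct and nonadjacent. Add a vertex $w$ adjacent to all neighbours of $u$ and all neighbours of $v$, and then add the edge $uv$. The new independence complex is the stellar subdivision of $\operatorname{Ind}(G)$ at the face $\{u,v\}$, so it is homeomorphic to $\operatorname{Ind}(G)$.

Now let $G$ be the graph whose vertices are the nonempty faces of $K$, with two faces adjacent when neither contains the other. Then $\operatorname{Ind}(G)$ is the barycentric subdivision of $K$. Draw $G$ with straight edges in general position. There are $O(s^4)$ crossings.

At each crossing, apply (a) to both edges. We may then place the crossings in disjoint discs, each containing just two paths $p,u,p'$ and $q,v,q'$, with $p,q,p',q'$ on the boundary in this cyclic order.

In each disc, apply (c) to $u,v$. Identify the disc with the round disc of radius $4$, and redraw its contents with straight edges and vertices at
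$$p,p'=(0,\pm4),\qquad q,q'=(\pm4,0),\qquad w=(0,0),\qquad u=(2,1),\qquad v=(1,2).$$
There are now exactly three crossings in the disc:

| crossing edges | witness |
|---|---|
| $up$ and $vq$ | $uv$ |
| $up'$ and $wq$ | $wp'$ |
| $vq'$ and $wp$ | $wq'$ |

The nine edges in this table are distinct. So three applications of (b) remove the three crossings. We have used a bounded number of moves for each original crossing, and the resulting graph $G_1$ is planar. ∎

### 3.3 Proof of Theorem D

Take $G_1$ from Lemma 6. Form a hypergraph $H$ with vertex set $E(G_1)$, having one edge for each vertex $v$ of $G_1$, namely the set of edges incident to $v$. Then $M(H)=\operatorname{Ind}(G_1)$. The incidence graph of $H$ is $\operatorname{sd}G_1$, so $H$ is planar.

Enlarge each edge of size less than two to size two, using new vertices that belong to no other edge. This affects neither planarity nor $M(H)$. Now make the following replacements.

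1. While there is an edge of size $j\ge4$, replace it by the gadget of Lemma 4. Take $P_1$ to be two of its vertices that are consecutive in the planar cyclic order. The new edges have sizes $3,2,2,j-1$.
2. Replace each edge of size three by the gadget of Lemma 5. The result is a loopless multigraph $G_2$.
3. Replace each edge of $G_2$ by a path of length four. This is the gadget of Lemma 4 with $|P_1|=|P_2|=1$.

Each gadget can be drawn in a disc with its terminals on the boundary in the required cyclic order, so planarity is preserved. There are $O(s^4)$ replacements in all.

The final graph is $\operatorname{sd}G$, where $G=\operatorname{sd}G_2$ is simple, bipartite and planar. By Lemma 3, an $O(s^4)$-fold suspension of $M(H)$ is a homotopy retract of $M(\operatorname{sd}G)$. Lemma 6 completes the proof. ∎

## 4. Planar universality

*Proof of Theorem B.* Take $G$ from Theorem D. For each edge $k$ of $G$, keep $k$ and add a new path of length three alongside it, with the same ends. Together they form a $4$-cycle $O_k$. Add bridges to make the graph connected, and add one pendant edge. The resulting graph $\Gamma_K$ is simple, bipartite and planar, and has $O(s^4)$ edges.

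Let $B=B'=\operatorname{sd}G$. The particles are the edges of $G$, and $C=V(G)$. Put $n_0=|E(G)|$.

Suppose that $\Gamma$ contains $\Gamma_K$ as a subgraph. For an edge $k=cc'$ of $G$, let $T_k$ be the open edge $k$. Its boundary in $\Gamma$ is $\{c,c'\}$, so (R1) holds.

The graph $\Theta_k(B)$ is a circle with two edges, $kc$ and $kc'$. Let $f_k$ map it homeomorphically onto $O_k$, sending $+$ to the midpoint of $k$ and $-$ to the midpoint of the added path. Choose $f_k$ so that the edge $kc$ passes through $c$ and the edge $kc'$ passes through $c'$. Then (R2) holds.

Distinct cycles $O_k$ meet only at vertices of $G$, which gives (R3) and (R4). The added pendant edge of $\Gamma_K$ is a spare edge.

By Proposition 2, $\Sigma M(\operatorname{sd}G)$ is a stable retract of $F_n(\Gamma)$ and of $U_n(\Gamma)$ for all $n\ge n_0$. Now apply Theorem D. ∎

*Proof of the Corollary.* Every finitely generated abelian group is $H_1(K)$ for some finite $2$-complex $K$. This proves the first assertion.

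For the second, write $q=\sum_{i=0}^t\epsilon_i2^i$ in binary. The presentation
$$\bigl\langle a_0,\dots,a_t\ \bigm|\ a_{i+1}=a_i^2\ \ (0\le i<t),\quad a_0^{\epsilon_0}\cdots a_t^{\epsilon_t}=1\bigr\rangle$$
defines $\mathbb Z/q$ and has total length $O(\log q)$. Its presentation complex has a triangulation with $O(\log q)$ faces. Apply Theorem B to this triangulation. ∎

## 5. Graphs of large minimum degree

We use two theorems of Kühn and Osthus about simple graphs.

**Induced subdivisions [KO2].** For every graph $H$ and every integer $t$ there is an $\ell$ such that every graph of average degree at least $\ell$ contains either $K_{t,t}$ as a subgraph or a subdivision of $H$ as an induced subgraph.

**Partitions [KO1].** For every $\ell$ there is a $d$ with the following property. The vertices of every graph of minimum degree at least $d$ can be partitioned into nonempty sets $V_1,V_2$, each inducing a subgraph of minimum degree at least $\ell$, such that every vertex of $V_1$ has at least $\ell$ neighbours in $V_2$.

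The idea is to find an induced subdivision of $\Gamma_K$, and to block each vertex outside it using two additional particles.

*Proof of Theorem C.* Keep $G$ and $\Gamma_K$ from Section 4, and put $B_0=\operatorname{sd}G$. Choose $t$ with $\Gamma_K\subset K_{t,t}$. Take $\ell\ge10$ from the first theorem, applied to $\Gamma_K$ and $t$. Then take $d$ from the second theorem.

Let $\Gamma$ have minimum degree at least $d$, and let $V_1,V_2$ be the resulting partition. If $\Gamma[V_1]$ contains $K_{t,t}$, Theorem B applies. Otherwise $\Gamma[V_1]$ contains an induced subdivision $H$ of $\Gamma_K$. We regard $V(G)$ as a subset of $V(H)$.

Put $W=V(\Gamma)\setminus V(H)$. Since $W\supset V_2$, the graph $\Gamma[W]$ has minimum degree at least $10$. Every graph has an orientation in which indegree and outdegree differ by at most one at each vertex. Using such an orientation of $\Gamma[W]$, choose five outgoing edges $e_w^1,\dots,e_w^5$ at each $w\in W$. All the chosen edges are distinct.

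**The bipartite graphs.** Put $C=V(G)\cup W$. The particles are the edges of $G$ and the pairs $(w,i)$ with $w\in W$ and $i\in\{1,2\}$. Let $B$ be the disjoint union of $B_0$ and the paths $(w,1),w,(w,2)$, for $w\in W$. Let $B'$ be obtained from $B$ by joining every particle to every vertex of $W$.

**The realization.** For an edge $k=cc'$ of $G$, let $L_k$ be the corresponding path in $H$. Let $T_k$ be the interior of $L_k$, together with all open edges joining its interior vertices to $W$. Since $H$ is induced, the boundary of $T_k$ lies in $\{c,c'\}\cup W$. Define $f_k$ as in Section 4, using the subdivided cycle $O_k$.

For a particle $(w,i)$, let $T_{(w,i)}$ be the open edge $e_w^i$. Its boundary lies in $W$. The graph $\Theta_{(w,i)}(B)$ is a single edge. Map it homeomorphically onto the arc that runs from the midpoint of $e_w^{i+2}$ through $w$ to the midpoint of $e_w^i$.

Conditions (R1) and (R2) hold by construction. The new arcs miss $H$, and they meet one another only when they pass through the same vertex $w$. This gives (R3). Each new arc lies in $\Gamma[W]$ and uses two edges of its own, which gives (R4). Any edge $e_w^5$ is a spare edge.

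**A left inverse.** We have
$$M(B)=M(B_0)*S,$$
where $S\cong S^{|W|-1}$ is a join of copies of $S^0$, one for each $w\in W$. Let $\rho$ be the facet of $S$ formed by the edges joining $(w,1)$ to $w$, for all $w\in W$.

The matching $\rho$ covers $W$. So it has the same link, namely $M(B_0)$, in $M(B)$ and in $M(B')$. Let $D\subset M(B)$ and $D'\subset M(B')$ be the subcomplexes of faces that do not contain $\rho$. Then $M(B)/D=M(B')/D'$.

Moreover, $D$ is the join of $M(B_0)$ with the complement of an open facet in $S$, so $D$ is contractible. Hence the composite
$$M(B)\longrightarrow M(B')\longrightarrow M(B')/D'$$
is a homotopy equivalence, and $M(B)\to M(B')$ has a left homotopy inverse.

By Proposition 2, the space $\Sigma M(B)=\Sigma^{|W|+1}M(B_0)$ is a stable retract of $F_n(\Gamma)$ and of $U_n(\Gamma)$ for every $n\ge|E(G)|+2|W|$. Theorem D completes the proof. ∎

## 6. Remaining questions

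Our counterexamples do not decide whether $H_2(F_n(\Gamma))$ can have torsion, or whether torsion occurs for three or four ordered particles.

It also remains open whether the torsion of $H_i(F_n(\Gamma))$ has bounded exponent for fixed $i$. Ai and Shi [AS] proved such a bound for matching complexes. The number of suspensions in Theorem D therefore cannot be bounded independently of $K$, and unbounded torsion in a fixed degree would require a different construction.
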